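\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\renewcommand{\S}{\mathbb S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{The tangent cone of a $2$-dimensional sliding almost minimal set is unique, but may be approached slowly}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider almost minimal sets of dimension $2$ in $\R^n$, with or without a sliding boundary condition along a line. G.~David proved uniqueness of the tangent cone, and local $C^{1+\beta}$ descriptions, under a full length assumption on the cone. We remove this assumption. The tangent cone is unique at every point, with a logarithmic rate of convergence, and the set is $C^1$-equivalent to it at every interior point and at every boundary point where the cone is transverse to the line. The logarithm cannot be avoided: we construct a minimal set in $\R^4$ that converges to $Y\times Y$ at the exact rate $1/\log(1/r)$. Hence $Y\times Y$ does not have full length, and J.~Taylor's $C^{1+\beta}$ theorem is false in $\R^4$.

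\medskip\noindent{\bf R\'esum\'e.}
Un ensemble presque minimal glissant de dimension $2$ dans $\R^n$, bord\'e par une droite, a un unique c\^one tangent en chaque point, et lui est $C^1$-\'equivalent aux points int\'erieurs. La convergence est au moins logarithmique. Un exemple dans $\R^4$ montre qu'elle peut n'\^etre que logarithmique.

\medskip\noindent{\bf Key words.}
Almost minimal sets, sliding boundary, tangent cones, \L ojasiewicz inequality.

\part{Description of the results}

\section{Introduction}

By a theorem of J.~Taylor \cite{Ta}, a two-dimensional almost minimal set in $\R^3$ is locally the image of a minimal cone by a diffeomorphism with H\"older continuous derivative. David extended this to $\R^n$ in \cite{C1}, and studied sets bounded by a curve in \cite{D}. In both papers the decay estimates require the tangent cone to have the full length property, which plays the role of an epiperimetric inequality.

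Three questions are left open in the introduction of \cite{D}. Is the blow-up limit always unique? Is the set always $C^{1+\beta}$-equivalent to it? Does every minimal cone have full length? We show that the answer is yes for the first question and no for the two others. The statement that holds for all cones is $C^1$-equivalence.

\subsection{Sliding almost minimal sets}

Let $L$ be a line through the origin of $\R^n$, $n\ge3$, and let $E$ be closed in an open set $U$. A \emph{deformation} of $E$ in a closed ball $B\subset U$ is a continuous family of maps $\varphi_t:E\to\R^n$, $0\le t\le1$, such that $\varphi_0=\id$, $\varphi_t=\id$ on $E\sm B$, $\varphi_t(E\cap B)\subset B$, $\varphi_t(E\cap L)\subset L$, and $\varphi_1$ is Lipschitz. The set $\varphi_1(E)$ is a \emph{sliding competitor} for $E$ in $B$. We say that $E$ is \emph{sliding almost minimal}, with gauge function $h$, when $\H^2_{|E}$ is locally finite and
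\begin{equation}
\H^2(E\cap B)\le\H^2(\varphi_1(E)\cap B)+h(r)r^2
\end{equation}
for all such deformations, where $r$ is the radius of $B$. When $h=0$, $E$ is \emph{minimal}. As in \cite{D}, we always assume that $E$ is reduced (equal to the support of $\H^2_{|E}$) and that
\begin{equation}
h(r)\le C_hr^\beta\ \text{ for some }\beta\in(0,1].
\end{equation}
When the condition on $L$ is dropped we speak of \emph{plain} almost minimal sets. Such a set is sliding almost minimal for every line, so our results at $0\in L$ also cover interior points.

Set $B_r=B(0,r)$ and, when $0\in E$,
\[
\theta(r)=r^{-2}\H^2(E\cap B_r),\qquad \theta(0)=\lim_{r\to0}\theta(r),\qquad f(r)=\theta(r)-\theta(0).
\]
We measure distances between sets with
\[
d_{x,r}(E,F)=\frac1r\sup_{y\in E\cap B(x,r)}\dist(y,F)+\frac1r\sup_{y\in F\cap B(x,r)}\dist(y,E).
\]
A \emph{blow-up limit} of $E$ at $0$ is a limit of sets $r_k^{-1}E$ with $r_k\to0$. When there is only one, we call it the tangent cone.

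\subsection{Uniqueness, a $C^1$ description, and an example}

\begin{thm}\label{tA}
There are positive constants $\gamma$, $\ve_0$ and $C$, depending only on $n$ and $\beta$, with the following property. Let $E$ be sliding almost minimal in $B_{4r_1}$, with $0\in E$, and suppose that
\[
C_hr_1^\beta\le\ve\quad\text{and}\quad f(r_1)\le\ve
\]
for some $\ve\in(0,\ve_0]$. Then $E$ has a unique blow-up limit $X$ at $0$, and for $0<r\le r_1/20$,
\begin{equation}\label{eA}
|f(r)|\le C\ve^\gamma\Big(\log\frac{r_1}r\Big)^{-1-\gamma},\qquad
d_{0,r}(E,X)\le C\ve^\gamma\Big(\log\frac{r_1}r\Big)^{-\gamma}.
\end{equation}
\end{thm}

The assumptions always hold for $r_1$ small, so the tangent cone is unique at every point. Compare with Theorems 1.8, 1.9 and 22.2 of \cite{D}, which give a power decay, but only near a full length cone and with constants that depend on that cone. The proof also shows that, for each $n$, the densities of sliding minimal cones in $\R^n$ form a finite set.

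Call a sliding minimal cone $X$ \emph{tame} if, near each point of $X\cap L\sm\{0\}$, it coincides either with a half plane bounded by $L$, or with two half planes bounded by $L$ that make an angle strictly between $2\pi/3$ and $\pi$. Every cone such that $X\cap L=\{0\}$ is tame.

\begin{thm}\label{tB}
Let $E$ be sliding almost minimal near $0\in E$, and suppose that its tangent cone $X$ is tame. There are $r>0$ and a $C^1$ diffeomorphism $\Phi$ of $\R^n$ such that $\Phi(0)=0$, $D\Phi(0)=I$, $\Phi(L)=L$, and $E\cap B_r=\Phi(X)\cap B_r$.

In particular, a plain almost minimal set of dimension $2$ in $\R^n$ is $C^1$-equivalent, near each of its points, to its tangent cone at that point.
\end{thm}

For the last sentence, choose a line that meets the tangent cone only at its center.

Let $Y\subset\R^2$ be the union of three half lines that leave from $0$ with $120^\circ$ angles. Liang \cite{YxY} proved that $Y\times Y\subset\R^4$ is minimal. Whether it has full length is left open in Section 36 of \cite{D}.

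\begin{thm}\label{tC}
There is a plain minimal set $E$ in $B_{1/2}\subset\R^4$, with tangent cone $Y\times Y$ at $0$, such that for $r$ small
\begin{equation}\label{eC}
\frac{C^{-1}}{\log(1/r)}\le d_{0,r}(E,Y\times Y)\le\frac C{\log(1/r)},\qquad
\frac{C^{-1}}{\log^3(1/r)}\le f(r)\le\frac C{\log^3(1/r)}.
\end{equation}
\end{thm}

If $E$ were the image of a cone, near $0$, by a $C^{1+\beta'}$ diffeomorphism that fixes $0$, then $d_{0,r}(E,Y\times Y)$ would be $O(r^{\beta'})$. So $C^1$ cannot be replaced with any $C^{1+\beta'}$ in Theorem \ref{tB}, and \eqref{eA} cannot be replaced with a power decay, even when $h=0$. By Theorem 22.2 of \cite{D}, applied with a transverse line, $Y\times Y$ does not have full length.

We do not determine the best $\gamma$, and we only treat straight boundaries. At a point where the tangent cone consists of three half planes bounded by $L$, we do not obtain the local description that is missing in \cite{D}.

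\subsection{Earlier work and origin of the methods}

Without full length, David \cite{Hol} proved a biH\"older equivalence at interior points. David and Labourie \cite{DL} construct local biLipschitz parameterizations of some almost minimal sets on the way to an existence theorem. In $\R^3$, De Lellis and Glaudo \cite{DG} classified the minimal cones that contain $L$, and these have full length by \cite[Theorem 37.1]{D}; so our results matter for $n\ge4$. Colombo, Edelen and Spolaor \cite{CES} prove $C^{1+\beta}$ regularity for varifolds near integrable polyhedral cones, and leave open the existence of non-integrable ones. Feuvrier observed that $Y\times Y$ fails a sufficient condition for full length; see \cite[Section 36]{D}. For two-dimensional integral currents, uniqueness is due to White \cite{W1} in the interior and to Hirsch and Marini \cite{HM} at a boundary.

Theorem \ref{tA} starts from the main comparison estimate of \cite{D}, which reduces the problem to nets of geodesics. We replace full length with a \L ojasiewicz inequality. This use of analyticity goes back to Simon \cite{Si}, and our version is modeled on the log-epiperimetric inequality of Engelstein, Spolaor and Velichkov \cite{ESV} for cones with smooth links. Here the length is not a smooth function of the net, because arcs that end on $L$ may collapse.

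Logarithmic convergence to non-integrable cones with smooth links was found by Adams and Simon \cite{AS}. Our example is given by an explicit formula, and most of the work is to prove that it minimizes. For this we use Liang's calibration \cite{YxY} and a penalization in the spirit of White \cite{W2}. The principle that a stationary surface inherits minimality from a strictly minimizing tangent cone comes from Hardt and Simon \cite{HS}.

\subsection{Notation}

We write $\S$ for the unit sphere. The letters $C$ and $c$ denote positive constants that may change from line to line. Integrals over two-dimensional sets are taken against $\H^2$. Numbers quoted from \cite{D} refer to the arXiv version.

\section{The results that we import}\label{s2}

The following facts hold when the gauge function is small enough.

\begin{itemize}
\item[(A)] $E$ is rectifiable, and $C^{-1}r^2\le\H^2(E\cap B(x,r))\le Cr^2$ when $x\in E$ and $B(x,2r)\subset U$, with $C=C(n)$. See \cite{Sl}.
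\item[(B)] A local Hausdorff limit of almost minimal sets whose gauge functions tend to $0$ is minimal, and the measures $\H^2$ on these sets converge weakly \cite[Theorems 10.8, 10.97, 22.1]{Sl}. In particular, the sliding minimal cones form a compact set.
\item[(C)] The function $\theta(r)\exp\big(C\int_0^rh(2t)\,dt/t\big)$ is nondecreasing, and the blow-up limits at $0$ are sliding minimal cones of density $\theta(0)$ \cite[Theorem 28.7, Corollary 29.53]{Sl}.
\item[(D)] For each $\delta>0$ there is $\ve>0$ such that, if $B_{2R}\subset U$, $C_hR^\beta\le\ve$ and $f(R)\le\ve$, then $d_{0,9R/10}(E,X)\le\delta$ for some sliding minimal cone $X$ \cite[Proposition 30.19]{Sl}.
\item[(E)] Near a point of $X\sm L$, a sliding minimal cone $X$ coincides with a plane, or with three half planes that make $120^\circ$ angles along a line \cite[Proposition 2.1]{D}.
\end{itemize}

A \emph{net} is a finite union $N\subset\S$ of nondegenerate arcs of great circles, of lengths at most $2\pi/3$, that meet only at their endpoints. Let $Z$ be the cone over $N$, and set
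\[
\alpha(N)=\sup\big\{\H^2(Z\cap\ol B_1)-\H^2(Z'\cap\ol B_1)\,;\ Z'\text{ is a sliding competitor for $Z$ in }\ol B_1\big\}.
\]

\begin{pro}[David]\label{pD}
For each sliding minimal cone $X$ there are $\ve(X)>0$, $c(X)>0$ and $M(X)$, depending also on $\beta$, with the following property. Let $E$ be sliding almost minimal in $U$, and set
\[
\lambda(r)=r^{-1}\H^1(E\cap\partial B_r),\qquad g(r)=\tfrac12\lambda(r)-\theta(r)+h(r).
\]
For almost every $r$ such that $B_{2r}\subset U$, $C_hr^\beta\le\ve(X)$ and $d_{0,2r}(E,X)\le\ve(X)$, either $g(r)\ge c(X)$, or there is a net $N$ with at most $M(X)$ arcs such that
\begin{equation}\label{eD}
\H^1(N)\le\lambda(r)\quad\text{and}\quad g(r)\ge c(X)\big[\lambda(r)-\H^1(N)+\alpha(N)\big].
\end{equation}
\end{pro}

This is what Sections 5--16 of \cite{D} prove before the full length property is used. The net is the set $\rho^\ast$ of that paper, without its isolated points. The first inequality and the term $\lambda-\H^1(N)$ come from (15.45) and (15.46). The term $\alpha(N)$ comes from (16.10)--(16.21), where a competitor for the cone over $\rho^\ast$ is inserted at the tip. The alternative $g\ge c(X)$ corresponds to (16.27) and (16.30). The estimate is used in this form, without full length, in \cite{D} itself; see Remark 19.3 and the proof of Lemma 19.4 there.

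\part{Decay without the full length condition}

\section{A net can be improved unless its length is exceptional}

\begin{lem}\label{lnet}
For each $M$ there are a finite set $\Sigma\subset\R$, an exponent $p\in(1,2)$, and $c>0$, depending only on $n$ and $M$, such that
\[
\alpha(N)\ge c\,\dist(\H^1(N),\Sigma)^p
\]
for every net $N$ with at most $M$ arcs.
\end{lem}

We shall use the nonsmooth \L ojasiewicz inequality of \cite[Theorem 3.1]{BDL}. Let $\ell:\R^m\to\R\cup\{+\infty\}$ be subanalytic, with a closed domain on which it is continuous. For each point $a$ of the domain there are $\kappa\in(0,1)$ and $C$ such that
\begin{equation}\label{eKL}
|\ell(w)-\ell(a)|^\kappa\le C|\xi|
\end{equation}
whenever $w$ is close to $a$ and $\xi$ is a Fr\'echet subgradient of $\ell$ at $w$. (This is stated there when $a$ is critical. Otherwise the subgradients stay away from $0$ near $a$, and \eqref{eKL} is clear.)

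\begin{proof}[Proof of Lemma \ref{lnet}]
Cut the arcs at the points of $N\cap L$, and call these vertices pinned. There are finitely many possibilities for the resulting graph, together with the positions of its pinned vertices, so we may fix one.

Let $\mathcal D$ be the set of maps $w$ from the vertices to $\S$ that leave the pinned vertices in place and send adjacent vertices to points at geodesic distance at most $3\pi/4$. Edges are allowed to collapse or to cross. Let $\ell(w)$ be the sum of the lengths of the edges, and set $\ell=+\infty$ outside of $\mathcal D$. Then $\mathcal D$ is compact and $\ell$ is continuous on it. It is subanalytic, because the length $t\in[0,3\pi/4]$ of an edge with endpoints $a,b$ is defined by $\cos t=\langle a,b\rangle$. Cover $\mathcal D$ with finitely many neighborhoods where \eqref{eKL} holds, and let $\Sigma$ be the set of the corresponding values $\ell(a)$. Increasing $\kappa$ if needed, we get $p=2\kappa\in(1,2)$ such that
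\begin{equation}\label{eKL2}
\dist(\ell(w),\Sigma)^p\le C|\xi|^2
\end{equation}
for all $w\in\mathcal D$ and all subgradients $\xi$ at $w$.

Let $v\in\mathcal D$ describe $N$. Let $A$ be a large constant, and let $w$ minimize $\ell(w)+A|w-v|^2$. Set $d=|w-v|$ and $\Delta=\ell(v)-\ell(w)$. Then $\Delta\ge Ad^2$, so $d$ is small. Also $2A(v-w)$ is a subgradient at $w$, so \eqref{eKL2} yields $\dist(\ell(w),\Sigma)^p\le CA\Delta$. Since $\Delta$ is bounded,
\begin{equation}\label{egap}
\dist(\ell(v),\Sigma)^p\le CA\Delta.
\end{equation}

We now turn the move from $v$ to $w$ into a competitor. Consider an edge with endpoints $a,b$ in $v$ and $a',b'$ in $w$. For $s,t\in[0,1]$, set $a_t=a+t(a'-a)$, $b_t=b+t(b'-b)$, and
\[
\gamma_t(s)=\frac{(1-s)a_t+sb_t}{|(1-s)a_t+sb_t|}.
\]
The denominator is at least $1/4$, so $|\partial_t\gamma_t|\le Cd$. The length of $\gamma_t$ is $2\arcsin(|e(t)|/2)$, where $e(t)=a_t/|a_t|-b_t/|b_t|$. Since $|e''|\le Cd^2$,
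\[
|e(t)|\le(1-t)|e(0)|+t|e(1)|+Cd^2.
\]
The function $2\arcsin(\cdot/2)$ is increasing, convex and Lipschitz on the relevant interval $[0,19/10]$. Hence the total length of the curves $\gamma_t$ is at most $\ell(v)-t\Delta+Cd^2$.

Define $\varphi$ on the cone $Z$ by $\varphi(r\gamma_0(s))=r\gamma_{1-r}(s)$ for $r\le1$, and $\varphi=\id$ outside of $B_1$. The definitions agree on common edges, and $\varphi$ is Lipschitz on each face. The faces are convex sectors that meet only along edges or at $0$, so $\varphi$ is Lipschitz on $Z$. It preserves $|x|$ and fixes $Z\cap L$. By linear interpolation with the identity, $\varphi(Z)$ is a sliding competitor.

Since $\partial_t\gamma_t\perp\gamma_t$, the area element of $(r,s)\mapsto r\gamma_{1-r}(s)$ is at most $r|\partial_s\gamma_{1-r}|(1+Cd^2)$. Therefore
\[
\H^2(\varphi(Z)\cap\ol B_1)\le(1+Cd^2)\int_0^1r\big[\ell(v)-(1-r)\Delta+Cd^2\big]dr\le\frac{\ell(v)}2-\frac\Delta6+C'd^2,
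\]
where $C'$ does not depend on $A$. With $A\ge12C'$ we get $\alpha(N)\ge\Delta/12$, and we conclude with \eqref{egap}.
\end{proof}

\section{A differential inequality, and the tangent cone is unique}

In this section we prove Theorem \ref{tA}. We may assume that $r_1=1$ and $h(r)=\ve r^\beta$.

\medskip\noindent{\bf Step 1. The density excess decays.}
By (A) and (C), if $A$ is large enough, then
\[
\tilde f(r)=f(r)+A\ve r^\beta
\]
is positive and nondecreasing on $(0,1]$. Thus $|f|\le C\ve$ there. By (D), for each $r\le1/4$ the set $E$ is as close as we want, in $B_{2r}$, to a sliding minimal cone. Cover the compact set of these cones with finitely many balls, centered at cones $X$ and with radii $\ve(X)/10$. If $\ve_0$ is small, Proposition \ref{pD} applies to almost every $r\le1/4$, with constants $c$ and $M$ that depend only on $n$ and $\beta$. Let $\Sigma$ and $p$ be given by Lemma \ref{lnet} for this $M$.

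We claim that $g\ge0$ and $\dist(2\theta,\Sigma)^p\le C(g+h)$ for these $r$. This is clear when $g\ge c$, because $\theta$ is bounded. Otherwise $\lambda$ is bounded, and \eqref{eD} and Lemma \ref{lnet} give $\dist(\lambda,\Sigma)^p\le Cg$. The claim follows because $|\lambda-2\theta|\le2g+2h$.

By the coarea inequality, $r\theta'\ge\lambda-2\theta=2g-2h$ almost everywhere. So, if $A$ is large enough,
\begin{equation}\label{eode}
r\tilde f'(r)\ge c\,\dist(2\theta(r),\Sigma)^p+\ve r^\beta\quad\text{for almost every }r\le1/4.
\end{equation}
Since $\tilde f$ is monotone and bounded, \eqref{eode} forces $2\theta(0)\in\Sigma$. (When we apply this to cones, we see that their densities form a finite set.) As $\Sigma$ is finite and $|f|\le C\ve$, we get $\dist(2\theta,\Sigma)=2|f|$ if $\ve_0$ is small. Then \eqref{eode} gives $r\tilde f'\ge c\tilde f^p$.

Set $q=1/(p-1)>1$. We integrate the derivative of the monotone function $\tilde f^{1-p}$ and get that $\tilde f(r)\le C(\ve^{-1/q}+\log(1/r))^{-q}$. It will be enough to remember that
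\begin{equation}\label{edec}
|f(r)|+\ve^{1/2}r^{\beta/2}\le Cs(r)^{-q}\ \text{ for }r\le1/4,\quad\text{where }s(r)=\ve^{-1/(2q)}+\log(1/r).
\end{equation}

\medskip\noindent{\bf Step 2. The rescaled measures vary slowly.}
For $u\in C^1_c(B_2)$ and $r\le1/4$, set $\mu_r(u)=r^{-2}\int_Eu(x/r)$. The vector field $V(x)=u(x/r)x$ is radial, so for $|t|\le c/\|u\|_{C^1}$ the diffeomorphism $x+tV(x)$ gives a sliding competitor in $\ol B_{2r}$. We expand its area, take $t=\pm c\,\ve^{1/2}r^{\beta/2}/\|u\|_{C^1}$, and get
\[
\Big|r^{-2}\int_E\operatorname{div}_EV\Big|\le C\|u\|_{C^1}\ve^{1/2}r^{\beta/2}.
\]
Let $x^\perp$ be the component of $x$ normal to $E$. Then $\operatorname{div}_EV=2u(x/r)+r^{-1}\langle\nabla u(x/r),x-x^\perp\rangle$, and so
\begin{equation}\label{evar}
r\frac d{dr}\mu_r(u)=-r^{-3}\int_E\langle\nabla u(x/r),x^\perp\rangle+O\big(\|u\|_{C^1}\ve^{1/2}r^{\beta/2}\big).
\end{equation}

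First take $u=\chi(|x|)$, where $\chi$ is nonincreasing, equal to $1$ on $[0,1/2]$, and vanishes on $[1,\infty)$. Then $\mu_r(u)=\int\theta(rt)t^2|\chi'(t)|dt$, and the main term of \eqref{evar} is $r^{-3}\int_E|\chi'(|x|/r)|\,|x^\perp|^2|x|^{-1}$. We integrate against $dr/r$ and use Fubini and \eqref{edec}. This gives
\[
\int_{E\cap B_r}\frac{|x^\perp|^2}{|x|^4}\le Cs(r)^{-q}\quad\text{for }r\le1/8.
\]
Cut $B_r$ into the annuli where $2^ks(r)\le s(|x|)<2^{k+1}s(r)$, $k\ge0$. By (A), the integral of $|x|^{-2}$ on the part of $E$ in such an annulus is at most $C2^ks(r)$. By Cauchy--Schwarz, and because $q>1$,
\begin{equation}\label{eL1}
\int_{E\cap B_r}\frac{|x^\perp|}{|x|^3}\le C\sum_{k\ge0}\big(2^ks(r)\big)^{(1-q)/2}\le Cs(r)^{(1-q)/2}.
\end{equation}

Now integrate \eqref{evar} for a general $u$, using \eqref{eL1}. We find that $\mu_r(u)$ has a limit $\mu_0(u)$, and
\begin{equation}\label{emu}
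|\mu_r(u)-\mu_0(u)|\le C\|u\|_{C^1}s(r)^{(1-q)/2}\quad\text{for }r\le1/16.
\end{equation}

\medskip\noindent{\bf Step 3. Conclusion.}
By (B), $\mu_0=\H^2_{|X}$ on $B_2$ for every blow-up limit $X$. Since $X$ is a reduced cone, it is unique.

Suppose that a point $y\in B_1$ lies in one of the sets $r^{-1}E$ and $X$, and at distance at least $t$ from the other one, with $t\le1/2$. Apply \eqref{emu} to a bump function on $B(y,t)$, with $\|u\|_{C^1}\le C/t$. By (A), $t^3\le Cs(r)^{(1-q)/2}$. Hence $d_{0,r}(E,X)\le Cs(r)^{(1-q)/6}$. This and \eqref{edec} give \eqref{eA}, with $\gamma=(q-1)/(24q)$. \qed

\part{A description of $E$ near a tame cone}

\section{We glue local charts}

The next lemma proves Theorem \ref{tB}, and will be used again for the example.

\begin{lem}\label{lglue}
Let $X$ be a tame cone. There are $e_0>0$ and a nondecreasing function $\eta$, with $\eta(0+)=0$, such that the following holds. Let $0\le a<b$, let $E$ be sliding almost minimal in $B_{4b}$, and suppose that
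\[
e(t):=d_{0,4t}(E,X)+C_ht^\beta\le e_0\quad\text{for }a<t<b.
\]
Then there is a $C^1$ map $\Theta$ from $\Omega=\{a<|x|<b\}$ to $\R^n$ such that $\Theta^{-1}(X)=E\cap\Omega$, $\Theta^{-1}(L)=L\cap\Omega$, and
\begin{equation}\label{eTheta}
|x|^{-1}|\Theta(x)-x|+|D\Theta(x)-I|\le\eta(e(|x|)).
\end{equation}
\end{lem}

\begin{proof}
By (E) and compactness, there is $c>0$ such that in each ball $B(x,10c|x|)$ the cone $X$ is empty, or a plane, or a union of at most three half planes that have the same boundary and lie in distinct planes. Call these planes and half planes the faces.

We first claim that, for $c$ small enough, the lemma holds on each ball $B(x,c|x|)$ separately, with a chart $\Theta_x$ whose error in \eqref{eTheta} tends to $0$ with $d_{0,2|x|}(E,X)+C_h|x|^\beta$. Away from $X$ we take the identity. Near a point of $X\sm L$, this is the interior regularity theorem, in the form given by Lemmas 6.2 and 6.4 and Remark 6.3 of \cite{D}.

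Near a point of $X\cap L$, Theorems 31.1 and 32.1 of \cite{D} say that $E$ consists of graphs, over the one or two faces $H_i$, of $C^1$ functions $\varphi_i$ that vanish on $L$ and have arbitrarily small Lipschitz norms. Extend $\varphi_i$ by odd reflection to the plane that contains $H_i$. Let $\pi_i$ be a linear projection onto that plane that sends the other face, if there is one, into $L$. The map $y\mapsto y+\sum_i\varphi_i(\pi_i(y))$ fixes $L$ and locally sends $X$ onto $E$; we take its inverse. A finite covering of $\S$ gives a uniform $c$, and the claim follows.

Cover $\R^n\sm\{0\}$ with balls $B(x_k,c|x_k|/10)$ of bounded overlap. Take a subordinate partition of unity, with $|D\chi_k|\le C/|x_k|$, and set $\Theta=\sum_k\chi_k\Theta_{x_k}$. Then \eqref{eTheta} holds.

Fix $y\in\Omega$, and let $\Theta_0$ be one of the charts used at $y$. On a ball $B'$ centered at $y$, with radius comparable to $|y|$, the map $S=\Theta\circ\Theta_0^{-1}$ is a pointwise convex combination of the transition maps $\Theta_{x_k}\circ\Theta_0^{-1}$. Each transition map is $C^1$-close to the identity and preserves $X$ and $L$. So it preserves the common boundary of the faces. It changes tangent planes very little, so it also preserves each face.

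By convexity, $S$ sends each face, its boundary, and $L$ into themselves. Since $S$ is $C^1$-close to the identity, it is injective, and the image of each of these sets covers that set in $\frac12B'$: the image is relatively open and closed there, by the inverse function theorem. Hence $\Theta(y)\in X$ if and only if $\Theta_0(y)\in X$, that is, $y\in E$. The same argument works for $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
By Theorem \ref{tA}, $e(t)$ tends to $0$ with $t$. Apply Lemma \ref{lglue} with $a=0$ and $b$ small. By \eqref{eTheta}, $\Theta$ has a $C^1$ extension to the origin, with $\Theta(0)=0$ and $D\Theta(0)=I$. Let $\chi$ be a cut-off function supported in $B_b$ and equal to $1$ on $B_{b/2}$. Then $\id+\chi(\Theta-\id)$ is a $C^1$ diffeomorphism of $\R^n$ that preserves $L$, and we take for $\Phi$ its inverse.
\end{proof}

\part{A minimal set that converges slowly}

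In this part $n=4$ and there is no boundary. We write down a set $E$, prove a quantitative form of the minimality of $Y\times Y$, and then compare $E$ with the solution of a minimization problem. Lemma \ref{lglue} will be applied with any transverse line.

\section{Construction of the set}

Identify $\R^4$ with $\mathbb C^2$, set $\omega=e^{2\pi\sqrt{-1}/3}$, and take all indices modulo $3$. Set
\[
a_i=(\omega^i,0),\qquad b_j=(0,\omega^j),\qquad a_i^\perp=\sqrt{-1}\,a_i,\qquad b_j^\perp=\sqrt{-1}\,b_j.
\]
The cone $X=Y\times Y$ is the union of the nine quadrants $H_{ij}=\R_+a_i+\R_+b_j$. Let $P_{ij}$ be the plane that contains $H_{ij}$. The maps $J_k(z,w)=(-\omega^{-k}w,\omega^kz)$ are orthogonal complex structures, and
\begin{equation}\label{eJ}
J_ka_i=b_{i+k},\qquad J_kb_j=-a_{j-k},\qquad J_0+J_1+J_2=0.
\end{equation}

Let $\ve>0$ be small. Define a small function $u$ on $(0,2]$ by $r=(\ve/u)\,e^{1/\ve-1/u}$. Then
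\begin{equation}\label{eu}
u(1)=\ve,\qquad ru'=\frac{u^2}{1-u},\qquad \lim_{r\to0}u(r)\log(1/r)=1.
\end{equation}
Multiply $u$ by a fixed smooth function equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and keep the name $u$. The function $v=(1-u)ru'-u^2$ is supported in $[1,2]$, where the first few derivatives of $u$ and $v$ are $O(\ve)$.

On the face $H_{ij}$ we set $J=J_{j-i}$ and use the polar coordinates $re^{\vartheta J}a_i=r(\cos\vartheta\,a_i+\sin\vartheta\,b_j)$, $0\le\vartheta\le\pi/2$. Define
\begin{equation}\label{ePsi}
\Psi(re^{\vartheta J}a_i)=re^{\vartheta J}\Big[a_i+\Big(u(r)+v(r)\frac{\sin4\vartheta}4J\Big)W\Big],\qquad W=-\frac\pi2b_i+m\,\vartheta\,b_j,
\end{equation}
where $m=2$ if $i=j$ and $m=-1$ otherwise. By \eqref{eJ} and $a_0+a_1+a_2=0$, the values on the edges are
\begin{equation}\label{eedge}
\Psi(ra_i)=r\Big(a_i-\frac\pi2u(r)b_i\Big),\qquad\Psi(rb_j)=r\Big(b_j-\frac\pi2u(r)a_j\Big),
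\end{equation}
whichever face we use. So $\Psi$ is well defined on $X$. The map $\psi=\Psi-\id$ is $C\ve$-Lipschitz and vanishes at $0$ and outside of $B_2$. Our example is $E=\Psi(X)$.

For a linear map $P$ from the plane of a face to $\R^4$, let $\cJ(P)$ be the Jacobian of $I+P$. Set $A=\{1\le|x|\le2\}$.

\begin{lem}\label{lstat}
For every compactly supported Lipschitz map $\varphi:X\to\R^4$,
\[
\int_X\cJ'(0)D\varphi=0\quad\text{and}\quad\Big|\int_X\cJ'(D\psi)D\varphi\Big|\le C\ve\int_{X\cap A}|\varphi|.
\]
\end{lem}

\begin{proof}
Let $i\ne j$, so that $\partial_\vartheta W=-Ja_i$. When $r\le1$, or when $\vartheta\in\{0,\pi/2\}$, we get from \eqref{ePsi} that
\[
r\partial_r\Psi=re^{\vartheta J}\big[a_i+(u+ru')W\big],\qquad
\partial_\vartheta\Psi=J\,re^{\vartheta J}\big[(1-u)a_i+(u+v)W\big].
\]
Since $u+v=(1-u)(u+ru')$, we have $\partial_\vartheta\Psi=(1-u)J(r\partial_r\Psi)$ at these points. Thus for $r\le1$ the face is a $J$-complex curve, and its mean curvature vanishes. When $i=j$, the face is a planar domain in the $J_0$-complex line $P_{ii}$. So the mean curvature of all the faces is $O(\ve)$ and supported in $\Psi(X\cap A)$.

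Let $t$ be the unit tangent vector to an edge, directed away from $0$. In all cases, the inner conormal of the face $\Psi(H_{ij})$ is $J_{j-i}t$ along $\vartheta=0$ and $-J_{j-i}t$ along $\vartheta=\pi/2$. The three faces at an edge correspond to the three values of $j-i$, so their conormals add up to $0$ by \eqref{eJ}. The first variation formula on each face gives the inequality. The identity is the case $\psi=0$.
\end{proof}

Let us check \eqref{eC}. We have $|\psi(x)|\le C|x|u(|x|)$, while by \eqref{eedge} the point $\Psi(ra_0)$ lies at distance $\frac{\sqrt3\pi}4ru(r)$ from $X$. With \eqref{eu}, this gives the first half.

Since $E$ is stationary in $B_{1/2}$, the monotonicity identity says that $f(r)=\int_{E\cap B_r}|x^\perp|^2|x|^{-4}$. On the three planar faces $x^\perp=0$. On the others, $x^\perp$ is the normal part of $\Psi-r\partial_r\Psi=-r^2u'e^{\vartheta J}W$. The component of $W$ orthogonal to $P_{ij}$ has length $\sqrt3\pi/4$, so $|x^\perp|$ is comparable to $ru^2$. Hence $f(r)$ is comparable to $\int_0^ru^4\,dt/t$, and so to $u(r)^3$.

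It remains to prove that $E$ is minimal in $B_{1/2}$ when $\ve$ is small enough.

\section{The calibration of $Y\times Y$, with a remainder}

Let $g_0,g_1,g_2$ be the nonzero elements of $\mathbb Z_2^2$. We use flat chains with coefficients in $\Gamma=\mathbb Z_2^2\otimes\mathbb Z_2^2$, where all nonzero elements have norm $1$; see \cite{Fl}. A $2$-chain $T$ of finite mass is given by a rectifiable set $M_T$ and a multiplicity $m:M_T\to\Gamma\sm\{0\}$, and its mass is $\H^2(M_T)$.

Set $B^*=\ol B_{50}$ and $T_X=\sum_{i,j}(g_i\otimes g_j)[H_{ij}\cap B^*]$. Since $g_0+g_1+g_2=0$, the boundary of $T_X$ lies in $\partial B^*$. Let $\cC$ be the class of chains of finite mass, supported in $B^*$, with the same boundary as $T_X$. At a point of a rectifiable set, let $\tau$ be the distance from the tangent plane to the closest of the nine planes $P_{ij}$.

The next lemma with $c=0$ is Liang's argument \cite{YxY}; see also \cite{HLZ} for a treatment by operator norms.

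\begin{lem}\label{lcal}
There is $c>0$ such that $\H^2(M_T)\ge\H^2(X\cap B^*)+c\int_{M_T}\tau^2$ for $T\in\cC$.
\end{lem}

\begin{proof}
Let $\chi_{kl}:\Gamma\to\mathbb Z_2=\{0,1\}$ be the homomorphism such that $\chi_{kl}(g_i\otimes g_j)=1$ exactly when $i\ne k$ and $j\ne l$. Set $\pi_{kl}(x)=(\langle x,a_k^\perp\rangle,\langle x,b_l^\perp\rangle)$. This projection is injective, with Jacobian $3/4$, on the union of the four faces that carry $\chi_{kl}T_X$. The images of $\chi_{kl}T$ and $\chi_{kl}T_X$ by $\pi_{kl}$ are $2$-chains in $\R^2$ with the same boundary, so they are equal. We apply the area formula and sum over $k,l$. Each face is counted four times, so
\begin{equation}\label{ecal}
3\H^2(X\cap B^*)\le\int_{M_T}\sum_{k,l}\chi_{kl}(m)\,\big|\langle a_k^\perp\wedge b_l^\perp,\xi\rangle\big|,
\end{equation}
where $\xi$ is the unit tangent $2$-vector.

The integrand is the maximum of $\langle\Omega,\xi\rangle$ over the $2$-vectors $\Omega=\sum\pm\chi_{kl}(m)\,a_k^\perp\wedge b_l^\perp$. By the singular value decomposition, the comass of $\Omega$ is the maximum of $\langle\Omega,z\wedge w\rangle$ over unit vectors $z$ and $w$ in the first and second factors. This is at most the maximum of
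\[
\sum_{k,l}\chi_{kl}(m)\,s_kt_l,\qquad s_k=|\langle z,a_k^\perp\rangle|,\quad t_l=|\langle w,b_l^\perp\rangle|.
\]

If $m=g_i\otimes g_j$, the sum is $(\sum_{k\ne i}s_k)(\sum_{l\ne j}t_l)$. The first factor equals
\[
\max\big(\sqrt3\,|\langle z,a_i\rangle|,\ |\langle z,a_i^\perp\rangle|\big),
\]
and the second one is similar. So the comass is at most $3$. Equality forces $z=\pm a_i$ and $w=\pm b_j$, and then determines the signs, so that $\Omega=\pm3a_i\wedge b_j$.

Otherwise $m$ has rank two, and $\chi_{kl}(m)$ vanishes exactly on the graph of a permutation. After relabeling the $t_l$, the sum is $\sum_{k\ne l}s_kt_l$. Notice that $\sum s_k^2=3/2$ and $\bar s:=\sum s_k\le2$. Set $s_k'=s_k-\bar s/3$, and define $\bar t$ and $t'$ in the same way. By Cauchy--Schwarz,
\[
\sum_{k\ne l}s_kt_l=\frac23\bar s\,\bar t-\langle s',t'\rangle\le\Big(\frac32+\frac{\bar s^2}3\Big)^{1/2}\Big(\frac32+\frac{\bar t^2}3\Big)^{1/2}\le\frac{17}6<3.
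\]

There are finitely many $\Omega$. So the integrand in \eqref{ecal} is at most $3\max\big(1-c,\max_{i,j}|\langle a_i\wedge b_j,\xi\rangle|\big)\le3(1-c'\tau^2)$.
\end{proof}

In particular $X$ is minimal. The next lemma is related to the uniqueness theorem of \cite{Lu}, but the assumption on $\tau$ allows a short proof.

\begin{lem}\label{linner}
Let $F$ be minimal in an open ball $B$, with $\tau=0$ almost everywhere on $F$. If $F$ coincides with $X+p$ outside of a smaller concentric ball that contains $p$, then $F=(X+p)\cap B$.
\end{lem}

\begin{proof}
We may assume that $p=0$. Define $Z:\R^2\to\R^2$ by
\[
Z(s\omega^i+t\omega^{i+1})=s^2t^2(\omega^i+\omega^{i+1})\quad\text{for }s,t\ge0.
\]
It is $C^1$, and $Z$ and $DZ$ vanish on $Y$. For $e=\omega^i$, $\omega^{i+1}$ and $\omega^{i+2}$, the number $\langle\partial_eZ,e\rangle$ equals $st^2$, $s^2t$ and $2st(s+t)$ respectively. So the divergence of the field $(Z(z),0)$ along each $P_{kl}$ is nonnegative, and positive when $z\notin Y$.

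Multiply this field by a cut-off function that only varies where $F=X$. Since $F$ is stationary, we get that $F\subset Y\times\R^2$. By symmetry $F\subset\R^2\times Y$, so $F\subset X$. The constancy theorem on each face gives the equality.
\end{proof}

\begin{lem}\label{lstep}
There are $C_1$ and $\delta_0>0$ such that, for each $\delta\in(0,\delta_0]$, some $\lambda>0$ has the following property. If $F$ is almost minimal in $B_1$ with $h(r)\le\lambda r$, and if $d_{0,1}(F,X)\le\delta$ and $\int_{F\cap B_1}\tau^2\le\lambda$, then there is $p$ such that $|p|\le C_1\delta$ and $d_{p,1/8}(F,X+p)\le\delta$.
\end{lem}

\begin{proof}
Otherwise, take a limit $F$ of counterexamples with $\lambda\to0$. By (B), $F$ is minimal. Almost every point of $F$ is a flat point, near which the convergence is $C^1$ by the interior regularity theorem. So $\tau=0$ almost everywhere on $F$.

By Lemma \ref{lglue}, $F$ is a small $C^1$ deformation of $X$ in $\{1/40<|x|<1/5\}$. The tangent planes of the face that corresponds to $H_{ij}$ are close to $P_{ij}$, hence equal to $P_{ij}$. So $\langle x,a_i^\perp\rangle$ is a constant $s_{ij}=O(\delta)$ on that face. The three faces with a given $i$ have a common point, so $s_{ij}=s_i$ does not depend on $j$. The three faces with a given $j$ have a common point too, so $s_0+s_1+s_2=0$. The same holds for the constants $\langle x,b_j^\perp\rangle$.

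Thus there is $p$, with $|p|\le C_1\delta$, such that each face lies in the corresponding plane $p+P_{ij}$. Then the edges lie in the lines $p+\R a_i$ and $p+\R b_j$, and $F=X+p$ in $\{1/20<|x|<1/6\}$. By Lemma \ref{linner}, $F=X+p$ in $B_{1/6}$. This contradicts the choice of the sequence.
\end{proof}

\section{We compare $E$ with a minimizer}

We shall need to parameterize a competitor so that its tangential displacement is controlled by its normal displacement, in a way that allows translations. Set $Q=[0,\infty)^2$. For $\varphi:X\to\R^4$, set $\varphi_{ij}(x,y)=\varphi(xa_i+yb_j)$, let $\varphi_{ij}^\perp$ be the component orthogonal to $P_{ij}$, and let $\vec\varphi=(\varphi_{ij})_{i,j}:Q\to(\R^4)^9$.

\begin{lem}\label{lgauge}
Let $g,\psi:X\to\R^4$ be $\eta$-Lipschitz, with $\eta$ small. There is a homeomorphism $\sigma$ of $X$ such that $\sigma(0)=0$, $\sigma-\id$ is $C\eta$-Lipschitz, and $\varphi=(\id+g)\circ\sigma-\id-\psi$ satisfies
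\begin{equation}\label{egauge}
|\vec\varphi|\le C\sum_{i,j}|\varphi_{ij}^\perp|\quad\text{and}\quad|D\vec\varphi|\le C\sum_{i,j}|D\varphi_{ij}^\perp|\quad\text{almost everywhere on }Q.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal G\subset(\R^4)^9$ be the space of vectors
\[
\big(z_j+s_ja_i^\perp+w_i+t_ib_j^\perp\big)_{i,j},\qquad z_j\in\mathbb C\times\{0\},\quad w_i\in\{0\}\times\mathbb C,\quad s_j,t_i\in\R.
\]
Suppose that such a vector lies in $\mathcal T=\prod P_{ij}$. Then $\langle z_j,a_i^\perp\rangle+s_j=0$ for all $i$, so $s_j=0$ and $z_j=0$. Similarly $t_i=0$ and $w_i=0$. Hence $\mathcal G$ has dimension $18$ and is a complement of $\mathcal T$. So \eqref{egauge} holds as soon as $\vec\varphi$ takes its values in $\mathcal G$.

Let $\Pi$ be the projection onto $\mathcal T\simeq(\R^2)^9$ along $\mathcal G$. Extend $g_{ij}$ to $\R^2$ as an even function of each variable. For $q\in Q$, we solve
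\begin{equation}\label{efix}
(\sigma_{ij})_{i,j}=(q)_{i,j}-\Pi\big[\big(g_{ij}(\sigma_{ij})-\psi_{ij}(q)\big)_{i,j}\big]
\end{equation}
by the contraction principle. The solution is such that $\sigma_{ij}(q)-q$ is $C\eta$-Lipschitz in $q$, and \eqref{efix} says exactly that $\vec\varphi(q)\in\mathcal G$.

We check that edges go to edges. Consider a vector $(e_i)_{i,j}$ that does not depend on $j$. We can find $z$ and $s$ such that $\langle z,a_i^\perp\rangle+s=\langle e_i,a_i^\perp\rangle$ for all $i$. So its image by $\Pi$ has the form $(c_ia_i)_{i,j}$. Therefore, when $q=(x,0)$, the right-hand side of \eqref{efix} preserves the set of families $\sigma_{ij}=(x_i,0)$, and the solution belongs to this set. The other axis is treated in the same way, and $\sigma_{ij}(0)=0$ follows.

Thus $\sigma_{ij}$ is a small Lipschitz perturbation of the identity that maps each side of $Q$ onto itself. So it maps $Q$ onto $Q$. These nine maps agree on common edges, and define $\sigma$.
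\end{proof}

\begin{proof}[End of the proof of Theorem \ref{tC}]
We use four small constants, chosen in this order: $\delta$, the number $\lambda$ of Lemma \ref{lstep}, $\Lambda$, and $\ve$. The constants $C$ and $c$ do not depend on them, and $\eta$ denotes a number that tends to $0$ with $\delta$.

Let $\zeta$ be a Lipschitz function that vanishes on $\ol B_{1/2}$, is positive elsewhere, and equals $1$ outside of $B_{3/4}$. For $T\in\cC$, set
\[
\cA(T)=\H^2(M_T)+\Lambda\int_{M_T}\zeta(x)\dist(x,E).
\]
We shall prove that $T_E=\Psi_\sharp T_X$ minimizes $\cA$. This is enough. Indeed a deformation $\varphi_1$ of $E$ in a ball $B\subset B_{1/2}$ sends $T_E$ to a chain of $\cC$ carried by $\varphi_1(E)$, and $\zeta=0$ on $B$, so $\H^2(E\cap B)\le\H^2(\varphi_1(E)\cap B)$.

\medskip\noindent{\bf Step 1. A minimizer is almost minimal and close to $X$.}
By compactness and lower semicontinuity \cite{Fl}, $\cA$ has a minimizer $T$. Set $F=M_T$. The weight $1+\Lambda\zeta\dist(\cdot,E)$ is $C\Lambda$-Lipschitz on $B^*$. Comparison with cones shows that $e^{C\Lambda r}r^{-2}\H^2(F\cap B(x,r))$ is nondecreasing as long as the ball stays in $B^*$. This gives upper and lower density bounds. Hence, modulo a null set, $F$ is the support of $T$ in $B_{45}$, and it is Ahlfors regular there. Comparison with the Lipschitz images of $T$ shows that $F$ is almost minimal in $B_{45}$, with $h(r)=C\Lambda r$.

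We claim that $d_{0,40}(F,X)$ tends to $0$ with $\ve$ when $\Lambda$ is fixed. Take a sequence of values of $\ve$ that tends to $0$, and a limit $T_\infty\in\cC$ of corresponding minimizers. We have $\cA(T)\le\cA(T_E)\le\H^2(X\cap B^*)+C\ve$. By lower semicontinuity and Lemma \ref{lcal}, the masses converge, $T_\infty$ minimizes the mass in $\cC$, it has $\tau=0$ almost everywhere, and it is supported in $X\cup\ol B_{1/2}$.

By the constancy theorem on each face, the cycle $T_\infty-T_X$ vanishes outside of $\ol B_{1/2}$. The support of $T_\infty$ is minimal, so it equals $X$ in $B_{45}$ by Lemma \ref{linner}. The convergence of masses and the density bounds give the Hausdorff convergence of the supports, and the claim follows.

\medskip\noindent{\bf Step 2. A stopping time.}
Set $r_k=32\cdot8^{-k}$. We look for points $p_k$ such that
\[
d_{p_k,r_k}(F,X+p_k)\le\delta\quad\text{and}\quad|p_k-p_{k-1}|\le C_1\delta r_{k-1}.
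\]
By Step 1 we can take $p_0=\dots=p_5=0$. Continue as long as possible. If $p_k$ is the last point, set $p=p_k$ and $\rho=r_k$. If there is no last point, set $p=\lim p_k$ and $\rho=0$. In both cases $\rho<10^{-3}$. By Lemma \ref{lstep}, if $\Lambda$ is small enough,
\begin{equation}\label{estop}
\int_{F\cap B(p,\rho)}\tau^2\ge\lambda\rho^2.
\end{equation}
Also $|p-p_k|\le2C_1\delta r_k$ for all the points that we chose, so $d_{p,r}(F,X+p)\le C\delta$ for $\rho<r\le24$.

Apply Lemma \ref{lglue} to $F-p$ in $\{\rho<|x|<6\}$. Multiply $\Theta-\id$ by a cut-off function equal to $1$ on $\{3\rho\le|x|\le5\}$, with gradient at most $C/|x|$. Then invert and translate by $p$. We get a map $\id+g$, where $g$ is $\eta$-Lipschitz and $g(0)=p$, such that the image of $X$ coincides with $F$ in $B_4\sm D$, where $D=\ol B(p,3\rho)$.

Let $\sigma$ and $\varphi$ be given by Lemma \ref{lgauge}, and set
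\[
G=(\id+g)\circ\sigma=\id+\psi+\varphi.
\]
Then $G(X)=F$ in $B_4\sm D$. Also $\varphi$ is $C\eta$-Lipschitz, and $|\varphi|\le C\eta$ on $X\cap B_4$.

\medskip\noindent{\bf Step 3. We subtract $\psi$ from the minimizer.}
Define $R$ on $G(X)$ by $R(G(x))=x+\varphi(x)$. Then $R-\id=-\psi\circ G^{-1}$ is $C\ve$-Lipschitz and vanishes outside of $B_{5/2}$. Extend it to a $C\ve$-Lipschitz map on $\R^4$ that vanishes outside of $B_3$. Thus $R$ is biLipschitz and $R_\sharp T\in\cC$. Set $F'=R(F)$ and $\Delta=\int_{F'}\tau^2$. By Lemma \ref{lcal},
\begin{equation}\label{e1}
\H^2(F')-\H^2(X\cap B^*)\ge c\Delta.
\end{equation}

The map $R$ moves tangent planes by at most $C\ve$. So \eqref{estop} gives $\Delta\ge\lambda\rho^2/8$ if $\ve$ is small. For $x\in H_{ij}$ with $4\rho<|x|<3$, the point $x+\varphi(x)$ lies in $F'$, and $\tau\ge c|D\varphi_{ij}^\perp|$ at almost all these points. By \eqref{egauge},
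\begin{equation}\label{e2}
\rho^2+\int_{X\cap B_3}|D\varphi|^2\le C\lambda^{-1}\Delta.
\end{equation}

The Jacobian of $R$ on any plane is $1+O(\ve)$. In $B_3$, the sets $F$ and $G(X)$ differ only inside $D$, where both have measure at most $C\rho^2$. Hence
\begin{align*}
\H^2(F)-\H^2(F')&=\int_{X\cap B_2}\big[\cJ(D\psi+D\varphi)-\cJ(D\varphi)\big]+O(\ve\rho^2),\\
\H^2(E\cap B^*)-\H^2(X\cap B^*)&=\int_{X\cap B_2}\big[\cJ(D\psi)-\cJ(0)\big].
\end{align*}
Since $\cJ$ is smooth near $0$, the difference between the two integrands is
\[
\big[\cJ'(D\psi)-\cJ'(0)\big]D\varphi+O(\ve|D\varphi|^2).
\]
The first term vanishes outside of $B_2$. So we may cut off $\varphi$ outside of $B_2$ and apply Lemma \ref{lstat}. With \eqref{e1} and \eqref{e2}, we get
\begin{equation}\label{e3}
\H^2(F)-\H^2(E\cap B^*)\ge(c-C\lambda^{-1}\ve)\Delta-C\ve\int_{X\cap A}|\varphi|.
\end{equation}

\medskip\noindent{\bf Step 4. The penalty controls the last term.}
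Set $\mathcal P=\int_F\zeta\dist(\cdot,E)$. We claim that
\begin{equation}\label{e4}
\int_{X\cap A}|\varphi|\le C\mathcal P+C\int_{X\cap B_3}|D\varphi|^2.
\end{equation}
Set $Q_1=\{q\in Q\,;\,1\le|q|\le2\}$, $Q_2=\{q\in Q\,;\,1/2\le|q|\le3\}$, and $t(q)=\dist(q,\partial Q)$. Let $c_0$ be a small absolute constant.

Suppose first that $q\in Q_1$ and $|\vec\varphi(q)|\le c_0t(q)$. Then the point of $E$ closest to $G_{ij}(q)=\Psi_{ij}(q)+\varphi_{ij}(q)$ lies on the face $\Psi(H_{ij})$, which is a $C\ve$-Lipschitz graph over a part of $P_{ij}$. So
\[
\dist(G_{ij}(q),E)\ge|\varphi_{ij}^\perp(q)|-C\ve|\varphi_{ij}(q)|.
\]
By \eqref{egauge}, $|\vec\varphi(q)|\le C\sum_{i,j}\dist(G_{ij}(q),E)$. The points $G_{ij}(q)$ lie in $F$, and $\zeta=1$ there. So these $q$ contribute at most $C\mathcal P$ to $\int_{Q_1}|\vec\varphi|$.

For the other points $q\in Q_1$, let $q'$ be a closest point of $\partial Q$. Since $\vec\varphi$ is $C\eta$-Lipschitz, we have $c_0t(q)<|\vec\varphi(q)|\le2|\vec\varphi(q')|$. We integrate in $t$ first, and then use the trace and Poincar\'e inequalities in $Q_2$. These points contribute at most
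\[
C\int_{\partial Q\cap Q_2}|\vec\varphi|^2\,d\H^1\le C\int_{Q_2}|D\vec\varphi|^2+C\Big(\int_{Q_1}|\vec\varphi|\Big)^2.
\]
The last term is at most $C\eta\int_{Q_1}|\vec\varphi|$ and can be absorbed. This proves \eqref{e4}.

Finally, \eqref{e2}, \eqref{e3} and \eqref{e4} give
\[
\cA(T)-\cA(T_E)\ge(c-C\lambda^{-1}\ve)\Delta+(\Lambda-C\ve)\mathcal P,
\]
which is nonnegative when $\ve$ is small enough. So $T_E$ minimizes $\cA$, the set $E$ is minimal in $B_{1/2}$, and Theorem \ref{tC} follows.
\end{proof}

\begin{thebibliography}{HLZ}
\bibitem[AS]{AS} D.~Adams and L.~Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, Indiana Univ. Math. J. 37 (1988).
\bibitem[BDL]{BDL} J.~Bolte, A.~Daniilidis and A.~Lewis, The \L ojasiewicz inequality for nonsmooth subanalytic functions with applications to subgradient dynamical systems, SIAM J. Optim. 17 (2007).
\bibitem[CES]{CES} M.~Colombo, N.~Edelen and L.~Spolaor, The singular set of minimal surfaces near polyhedral cones, arXiv:1709.09957.
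\bibitem[D1]{Hol} G.~David, H\"older regularity of two-dimensional almost-minimal sets in $\R^n$, Ann. Fac. Sci. Toulouse Math. 18 (2009).
\bibitem[D2]{C1} G.~David, $C^{1+\alpha}$-regularity for two-dimensional almost-minimal sets in $\R^n$, J. Geom. Anal. 20 (2010).
\bibitem[D3]{Sl} G.~David, Local regularity properties of almost- and quasiminimal sets with a sliding boundary condition, Ast\'erisque 411 (2019).
\bibitem[D4]{D} G.~David, A local description of $2$-dimensional almost minimal sets bounded by a curve, arXiv:1901.10171.
\bibitem[DL]{DL} G.~David and C.~Labourie, An existence theorem for sliding minimal sets, arXiv:2510.01905.
\bibitem[DG]{DG} C.~De Lellis and F.~Glaudo, Boundary Plateau laws I and II, arXiv:2610.37559 and arXiv:2610.37560.
\bibitem[ESV]{ESV} M.~Engelstein, L.~Spolaor and B.~Velichkov, (Log-)epiperimetric inequality and regularity over smooth cones for almost area-minimizing currents, Geom. Topol. 23 (2019).
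\bibitem[Fl]{Fl} W.~Fleming, Flat chains over a finite coefficient group, Trans. Amer. Math. Soc. 121 (1966).
\bibitem[HS]{HS} R.~Hardt and L.~Simon, Area minimizing hypersurfaces with isolated singularities, J. Reine Angew. Math. 362 (1985).
\bibitem[HM]{HM} J.~Hirsch and M.~Marini, Uniqueness of tangent cones to boundary points of two-dimensional almost-minimizing currents, arXiv:1909.13383.
\bibitem[HLZ]{HLZ} S.~Huang, X.~Liang and Z.~Zhang, Almgren minimality of products of simplex-skeleton cones, arXiv:2610.27845.
\bibitem[L1]{YxY} X.~Liang, Almgren and topological minimality for the set $Y\times Y$, J. Funct. Anal. 266 (2014).
\bibitem[L2]{Lu} X.~Liang, Sliding stability and uniqueness for the set $Y\times Y$, arXiv:2404.13543.
\bibitem[Si]{Si} L.~Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).
\bibitem[Ta]{Ta} J.~Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, Ann. of Math. 103 (1976).
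\bibitem[W1]{W1} B.~White, Tangent cones to two-dimensional area-minimizing integral currents are unique, Duke Math. J. 50 (1983).
\bibitem[W2]{W2} B.~White, A strong minimax property of nondegenerate minimal submanifolds, J. Reine Angew. Math. 457 (1994).
\end{thebibliography}

\end{document}
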